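\documentclass[a4paper,10pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{subsection}

\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\PSL}{PSL}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\disc}{disc}
\DeclareMathOperator{\norm}{norm}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\fO}{\mathfrak{O}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\fsl}{\mathfrak{sl}}
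\newcommand{\bff}{\mathbf{f}}
\newcommand{\CC}{\mathbf{C}}
\newcommand{\QQ}{\mathbf{Q}}
\newcommand{\ZZ}{\mathbf{Z}}
\newcommand{\FF}{\mathbf{F}}
\newcommand{\Qp}{\QQ_p}
\newcommand{\Zp}{\ZZ_p}
\newcommand{\Qpb}{\overline{\QQ}_p}

\title{The index of the adelic Galois image for modular forms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the joint adelic Galois image of a finite set of non-CM newforms, of weights between $2$ and $k$ and levels at most $N$, has index at most $(kN)^{Ckd}$ in the group predicted by Momose and Ribet. Here $d$ is the total degree of the fields fixed by the inner twists, and $C$ is an absolute constant. We also prove that this bound is best possible, apart from the value of $C$, whenever $kN$ is large.
\end{abstract}

\maketitle

\section*{Introduction}

Let $f$ be a newform of weight at least $2$ without complex multiplication. If $f$ comes from an elliptic curve, its adelic Galois representation has open image in $\GL_2(\hat\ZZ)$, by a theorem of Serre \cite{serre72}. In general, inner twists confine the image to a smaller group, built from a quaternion algebra over a subfield $F_f$ of the coefficient field. Momose \cite{momose} and Ribet \cite{ribet} identified this group and described the $p$-adic images, and Loeffler \cite[Theorem 2.3.1]{loeffler} proved that the adelic image is open in it.

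Call a non-empty collection $\bff=(f_1,\dots,f_n)$ of such newforms an \emph{independent family} if no member is Galois-conjugate to a twist of another. Loeffler's theorem extends to independent families \cite[\S3.4]{loeffler}. The joint image therefore has a finite index $\iota(\bff)$, whose definition we recall in \S\ref{sect:setup}. Our purpose is to determine how large this index can be. Put $d=\sum_i[F_{f_i}:\QQ]$. We prove the following two statements, in which $C$ and $c$ are positive absolute constants.
\begin{enumerate}
\item[(A)] (Theorem \ref{thm:upper}) Every independent family with weights $\le k$ and levels $\le N$ satisfies
\[ \iota(\bff)\le (kN)^{Ckd}. \]
\item[(B)] (Theorem \ref{thm:lower}) For all $k\ge2$ and $N\ge1$ with $kN$ sufficiently large, some such family satisfies
\[ \iota(\bff)\ge (kN)^{ckd}. \]
\end{enumerate}
Both are unconditional. For example, $n$ non-CM elliptic curves over $\QQ$ of conductor $\le N$, pairwise non-isogenous over $\overline\QQ$, have joint index at most $N^{O(n)}$. For the family of all level one eigenforms of weight $\le k$ we obtain $\log\iota(\bff)\asymp k^3\log k$. The families in (B) have $d\to\infty$. For fixed $k$ and $d$, statement (A) is polynomial in $N$; we do not address the question, which contains Serre's uniformity problem, of whether the index is then bounded.

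Earlier quantitative results are of two kinds. For a single newform of any weight, Billerey--Dieulefait \cite{BD} and Peaucelle \cite{peaucelle} bound the primes at which the residual image is small. This does not bound the index, which also depends on congruences modulo prime powers and on congruences between conjugate forms. For abelian varieties, and hence in weight two, isogeny estimates bound the index in terms of the Faltings height. See Lombardo \cite{lombardo1,lombardo2} and Furio \cite{furio} for elliptic curves, and Chen \cite{chen1,chen2} for varieties with real multiplication. Chen's theorem for products is the closest to (A). It holds over any number field, but its exponent is quadratic in the number of factors, and the method is not available in higher weight.

The exponent in (A) is linear in $d$ because we treat all the forms at once, rather than in pairs. As in \cite{lombardo1}, we pass from groups to Lie lattices using Pink's theory \cite{pink}. The lattice we obtain is a module over the adjoint trace ring, whose importance for such questions was shown by Conti, Lang and Medvedovsky \cite{CLM}. It then remains to bound the discriminant of this ring and the total depth of the Eisenstein and dihedral congruences. Section \ref{sect:local} contains the local lemmas, \S\ref{sect:one} bounds the congruences, and \S\ref{sect:joint} bounds the discriminant and proves (A). We prove (B) in \S\ref{sect:lower}.

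\subsection*{Conventions}
The constant $C$ may change from line to line. It is absolute and effectively computable, as are all implied constants. We write $v$ for the valuation on $\CC_p$ with $v(p)=1$. For real $e\ge0$, the symbol $p^e$ stands for the ideal $\{v\ge e\}$. The valuation of a matrix or power series is the infimum of those of its entries, and \emph{primitive} means of valuation $0$. We write $\Gamma'$ for the closed commutator subgroup of $\Gamma$, $\chi$ for the cyclotomic character (of Hodge--Tate weight $1$), and $I_p$ for the inertia group at $p$. For $g\in\GL_2$ we put $u(g)=\tr(g)^2/\det(g)$.

\section{Some $p$-adic lemmas}\label{sect:local}

\subsection{Lattices in $\fsl_2$}

\begin{lemma}\label{lem:module}
Let $A$ be a finite product of $p$-adic fields, and $\Lambda\subset\fsl_2(A)$ a $\Zp$-submodule normalised by a subgroup $\Gamma\subset\GL_2(A)$. Then $[\Lambda,\Lambda]$ is stable under multiplication by $u(g)$ for all $g\in\Gamma$.
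\end{lemma}

\begin{proof}
For $X,Y$ of trace zero we have
\[ (u(g)-1)[X,Y]=[gXg^{-1},Y]+[X,gYg^{-1}]+[g^{-1}Xg,\,g^{-1}Yg]. \]
By Zariski density it is enough to check this for diagonal $g$ and for $X,Y$ in the standard basis, where it is immediate.
\end{proof}

\begin{lemma}\label{lem:basis}
Let $T$ be an order in a finite \'etale $\Qp$-algebra $A$ with maximal order $\cO$, and let $M\subset A^m$ be a $T$-stable lattice. Then $[\cO M:M]\le[\cO:T]^m$, and $\#(M/\mathfrak bM)\le([\cO:T]\cdot\#(T/\mathfrak b))^m$ for every open ideal $\mathfrak b$ of $T$.
\end{lemma}

\begin{proof}
Both inequalities may be checked after an unramified extension of $\Zp$. For each maximal ideal of $\cO$, the condition that $m$ elements of $M$ give a basis of $\cO M$ modulo that ideal is the non-vanishing of a non-zero polynomial in their coordinates. Over a large enough residue field, all these conditions can be met together. So we may suppose that $T^m\subset M\subset\cO^m$, and then both claims are clear.
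\end{proof}

\begin{definition}\label{def:depth}
Let $E/\Qp$ be finite and $\Gamma\subset\GL_2(\cO_E)$ a closed subgroup.
\begin{enumerate}
\item The \emph{Eisenstein depth} $r(\Gamma)$ is the supremum of the $e\ge0$ such that $\Gamma$ is upper triangular modulo $p^e$ in some basis of $\cO_{E'}^2$, for some $E'$ with $[E':E]\le2$.
\item The \emph{dihedral depth} $t(\Gamma)$ is the supremum of the $e\ge0$ such that the trace vanishes modulo $p^e$ outside some open subgroup of index $2$. It is $0$ if there is no such subgroup.
\end{enumerate}
\end{definition}

\begin{lemma}\label{lem:stable}
Suppose $r=r(\Gamma)$ and $t=t(\Gamma)$ are finite. If a $\Gamma$-stable $\cO_E$-submodule $\Lambda\subset\fsl_2(\cO_E)$ has an element of valuation $\le a$, then $\Lambda\supset p^{a+6r+6t+13}\,\fsl_2(\cO_E)$.
\end{lemma}

\begin{proof}
Suppose $X\in\fsl_2(\cO_E)$ is primitive, and that for each $g\in\Gamma$ we have $gXg^{-1}\equiv\eta(g)X\bmod p^e$ with $\eta(g)$ a scalar. We claim that $e\le3r+3t+6$. We may assume $e>6$. Choose $\mu$ with $\mu^2=-\det X$; taking determinants gives $(\eta(g)^2-1)\mu^2\equiv0\bmod p^e$.

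Assume first that $(\eta(g)-1)\mu\equiv0\bmod p^{e/3-1}$ for all $g$. The singular matrix $Y=X-\mu$ then satisfies $gY\equiv\eta(g)Yg\bmod p^{e/3-1}$. Also $v(Y)\le1$, because $\tr Y=-2\mu$ and $X$ is primitive. So the saturation of the image of $Y$ is a line stable modulo $p^{e/3-2}$, and $e\le3r+6$.

Otherwise $v(\mu)<e/3$, so $\eta(g)\equiv\pm1\bmod p^{e/3-1}$, and the sign is a non-trivial continuous character of $\Gamma$. Where the sign is $-1$ we have
\[ \tr(g)X+\tr(gX)=gX+Xg\equiv0\bmod p^{e/3-1}. \]
Taking traces gives $2\tr(gX)\equiv0$, and hence $2\tr(g)\equiv0$. Thus $e\le3t+6$, which proves the claim.

Now let $b_0\le b_1\le b_2\le\infty$ be the valuations of the elementary divisors of $\Lambda$, so that $b_0\le a$. In an adapted basis, the first vector is an eigenvector for $\Gamma$ modulo $p^{b_1-b_0}$, and the last coordinate function is an eigenvector modulo $p^{b_2-b_1}$. Under the trace form, the dual of $\fsl_2(\cO_E)$ lies between $\fsl_2(\cO_E)$ and $\frac12\fsl_2(\cO_E)$. So this coordinate function gives a primitive eigenvector modulo $p^{b_2-b_1-1}$. Two applications of the claim finish the proof.
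\end{proof}

\subsection{Commutator subgroups}\label{sect:pink}

Let $A$ be a finite product of rings of integers of $p$-adic fields, with radical $J$. Let $P\ne1$ be a closed subgroup of $\SL_2(A)$ which is trivial modulo $J$ if $p$ is odd, and modulo $8$ if $p=2$. Put $\theta(g)=g-\frac12\tr g$ if $p$ is odd, and $\theta(g)=\log g$ if $p=2$. The inverse of $\theta$ is $X\mapsto\sqrt{1-\det X}+X$, respectively $X\mapsto\exp X$. Let $\Lambda$ be the $\Zp$-span of $\theta(P)$.

\begin{proposition}\label{prop:pink}
\mbox{}
\begin{enumerate}
\item \textup{(Pink)} If $p$ is odd, then $\theta$ maps $P'$ bijectively onto $[\Lambda,\Lambda]$.
\item If $p=2$ and $\Lambda$ has rank $n$, then $\exp(4^b[\Lambda,\Lambda])$ is a subgroup of $P'$, where $b=3+\lceil\log_2n\rceil$.
\end{enumerate}
\end{proposition}

\begin{proof}
For (1) see \cite[\S3]{pink}, or \cite[\S4]{bellaiche}. A logarithmic loss like the one in (2) also occurs in \cite{chen1}.

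To prove (2), let $g\in P$. As $P$ is pro-$2$, we have $(\Ad g-1)^n\Lambda\subset2\Lambda$. Since $v(j)-\lfloor j/n\rfloor\le\log_2n$ for all $j\ge1$, the series $\operatorname{ad}(\log g)=\log(\Ad g)$ maps $\Lambda$ into $2^{3-b}\Lambda$. Put $\Lambda_1=2^b\Lambda$ and $M=[\Lambda_1,\Lambda_1]$. Then $M\subset8\Lambda_1$ and $[\Lambda_1,M]\subset8M$. In particular $\exp M$ is a uniform group with Frattini quotient $M/2M$ \cite[Theorem 9.8]{DDMS}.

The degree $j$ term of the Campbell--Hausdorff series has $2$-adic denominator dividing $2^{j-1}$. It follows that for $X,Y\in\Lambda_1$,
\[ \log(e^Xe^Ye^{-X}e^{-Y})\equiv e^{\operatorname{ad}X}Y-Y\equiv[X,Y]\pmod{2M}. \]
Now $\Lambda_1$ is spanned by logarithms of elements of $P$, namely of $2^b$-th powers. The commutators of these elements therefore generate $\exp M$ topologically.
\end{proof}

\subsection{Torsion quotients of local representations}

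Let $E/\Qp$ be finite with uniformizer $\varpi$, and let $R=\cO_E/p^e$ with $e>0$. We regard characters of $\Zp^\times$ as characters of $I_p$ via $\chi$, and write $\Phi_m$ for the $m$-th cyclotomic polynomial. The first lemma is a torsion form of Tate's theorem \cite{tate}.

\begin{lemma}\label{lem:tate}
Let $\xi:\Zp^\times\to R^\times$ be a continuous character, and let $x\in\cO_E$ lift $\xi(1+2p)$. Each element $y$ of $(R(\xi)\otimes_{\Zp}\cO_{\CC_p})^{I_p}$ is killed by $p^2\Phi_{p^j}(x)$ for some $j\ge0$. If $\xi=\chi^m$ for an integer $m\ne0$, then $y$ is killed by $p^4m$.
\end{lemma}

\begin{proof}
By Ax's theorem \cite{ax}, an element of $\Qpb$ whose conjugates over $\Qp^{\rm nr}(\mu_{p^\infty})$ agree modulo $p^n$ is congruent modulo $p^{n-2}$ to an element of that field. Writing $R$ as a sum of cyclic groups, we deduce that $p^2y\in R\otimes\Zp^{\rm nr}[\mu_{p^\infty}]$.

The ring $\Zp^{\rm nr}[\mu_{p^\infty}]$ is the direct sum of $I_p$-stable submodules $A_j$, $j\ge0$. Here $A_0=\Zp^{\rm nr}[\mu_{2p}]$, and for $j\ge1$ the module $A_j$ is spanned by the roots of unity of order $p^{j+1}$ (of order $2^{j+2}$ if $p=2$). If $\gamma\in I_p$ has $\chi(\gamma)=1+2p$, then $\Phi_{p^j}(\gamma)$ kills $A_j$. So $\Phi_{p^j}(x)$ kills the $j$-th component of $p^2y$. Only finitely many components are non-zero, and the first assertion follows. For the second, take $x=(1+2p)^m$. Then $v(\Phi_1(x))=v(2pm)$, and $v(\Phi_{p^j}(x))=1$ for $j\ge1$.
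\end{proof}

\begin{lemma}\label{lem:nontrivial}
Let $V$ be a $\Zp$-lattice in a Hodge--Tate representation of $G_{\Qp}$ having a weight $h\ne0$. Suppose an open normal subgroup $I\subset I_p$ acts trivially on $V/p^n$, and that the Sylow $p$-subgroup of $I_p/I$ has a subnormal series of length $m$ with elementary abelian quotients. Then $n\le v(h)+4m+5$.
\end{lemma}

\begin{proof}
Let $\mathcal K/\Qp^{\rm nr}$ be the fixed field of $I$. The different of a tame extension has valuation $<1$, and that of an extension of degree $p$ has valuation $\le2$ \cite[III, \S6]{serreLF}. By the conductor--discriminant formula, the conductor of a character of order $p$ thus has valuation $\le4$, and so does the different of an elementary abelian $p$-extension. Hence the different of $\mathcal K/\Qp^{\rm nr}$ divides $p^{4m+1}$.

The module $V\otimes\cO_{\CC_p}(-h)$ has an $I_p$-invariant element not divisible by $p$. One of its coordinates gives an $I$-invariant $y\in\cO_{\CC_p}(-h)/p^n$ not divisible by $p$. Let $(b_i)$ be a basis of $\cO_{\mathcal K}$ over $\Zp^{\rm nr}$, with dual basis $(b_i^*)$ for the trace form. Then
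\[ p^{4m+1}y=\sum_i\big(p^{4m+1}b_i^*\big)\sum_{\sigma\in I_p/I}\sigma(b_iy). \]
The inner sums are $I_p$-invariant, so $p^{4m+5}hy=0$ by Lemma \ref{lem:tate}.
\end{proof}

\begin{lemma}\label{lem:wach}
Let $p$ be odd, and let $V$ be an $\cO_E$-lattice in a crystalline representation of $G_{\Qp}$ with weights in $[-h,0]$. Suppose $V$ has a quotient $R(\xi)$. Then for some integer $m$ with $|m|\le h$ we have $\xi\equiv\chi^m\bmod p^{e-\kappa}$ on $I_p$. Here $\kappa=0$ if $p>2h+1$, and $\kappa=2hp/(p-1)^2$ otherwise.
\end{lemma}

\begin{proof}
Let $\gamma$ be a topological generator of $\Gal(\Qp(\mu_{p^\infty})/\Qp)$. Put $c=\chi(\gamma)$, and let $x$ be the value of $\xi$ on a lift of $\gamma$ to $I_p$. The $(\varphi,\Gamma)$-module of $R(\xi)$ is $R(\!(\pi)\!)\mathbf e$, with $\varphi(\mathbf e)\in R^\times\mathbf e$ and $\gamma(\mathbf e)=x\mathbf e$.

By \cite[\S\S II--III]{berger}, the $(\varphi,\Gamma)$-module of $V$ is generated by its Wach module $\mathbf N$. This is a finitely generated $\cO_E[\![\pi]\!]$-module, stable under $\varphi$ and $\gamma$, such that $(\gamma-1)\mathbf N\subset\pi\mathbf N$ and $(\varphi(\pi)/\pi)^h\mathbf N$ lies in the span of $\varphi(\mathbf N)$. Let $\mathfrak N$ be its image in $R(\!(\pi)\!)\mathbf e$.

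We have $\mathfrak N\subset R[\![\pi]\!]\mathbf e$. Indeed, if the polar part of an element is non-zero and exactly divisible by $\varpi^i$, then its iterates under $\varphi$ have poles of unbounded order modulo $\varpi^{i+1}$. The image of $\mathfrak N$ modulo $\varpi$ is generated by some $\pi^j\mathbf e$. As $\varphi(\pi)\equiv\pi^p$, we have $(p-1)h+j\ge pj$, that is, $j\le h$. So some element of $\mathfrak N$ has primitive image $y$ in the free $R$-module $R[\![\pi]\!]\mathbf e/\pi^{h+1}$.

Write $(a,b)_n=\prod_{i=0}^{n-1}(a-c^ib)$. Since $(\gamma-c^i)\pi^i\mathfrak N\subset\pi^{i+1}\mathfrak N$, the operator $(\gamma,1)_{h+1}$ kills $y$. So does $(xc^h,\gamma)_{h+1}$, because $\gamma$ acts on $R[\![\pi]\!]\mathbf e/\pi^{h+1}$ by a triangular matrix with diagonal entries $x,xc,\dots,xc^h$. The $q$-binomial theorem \cite{GR} states that
\[ (a,z)_n=\sum_{j=0}^n\binom nj_{\!c}\,(a,b)_j\,(b,z)_{n-j}. \]
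Taking $n=2h+1$ and $b=\gamma$ shows that the scalar $(xc^h,1)_{2h+1}$ kills $y$. After lifting $x$ to $\cO_E$, this means that $\sum_{|i|\le h}v(x-c^i)\ge e$.

Choose $m$ for which $v(x-c^m)$ is largest. For $i\ne m$ we then have $v(x-c^i)\le v(c^{i-m}-1)$. These terms add up to at most $\sum_{j\ge0}\lfloor2h/((p-1)p^j)\rfloor\le\kappa$.
\end{proof}

\section{Congruences for one modular form}\label{sect:one}

\subsection{Setup}\label{sect:setupone}

In this section $f=\sum a_nq^n$ is a non-CM newform of weight $k\ge2$, character $\varepsilon$ and coefficient field $L$. We put $h=k-1$, and let $N$ be a common multiple of $8$ and the level. For an embedding $s:L\to\Qpb$, let $E_s$ be the closure of $s(L)$, and let $\rho_s:G_\QQ\to\GL_2(\cO_{E_s})$ be the associated representation on any stable lattice. We use the following standard facts.
\begin{enumerate}
\item[(a)] For $\ell\nmid Np$, the representation $\rho_s$ is unramified at $\ell$, and geometric Frobenius has trace $s(a_\ell)$ and determinant $s(\varepsilon(\ell))\ell^h$. The prime-to-$p$ conductor of $\rho_s$ divides $N$ \cite{carayol}.
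\item[(b)] At $p$, it is Hodge--Tate with weights $0$ and $-h$, and crystalline if $p\nmid N$ \cite{faltings,scholl}.
\item[(c)] If $p\nmid N$ and $p>5k$, then $I_p$ acts on the reduction of $\rho_s$ with characters $\{1,\omega_1^{-h}\}$ or $\{\omega_2^{-h},\omega_2^{-ph}\}$, where $\omega_i$ is a fundamental character of level $i$ \cite[Theorems 2.5, 2.6]{edixhoven}. In either case the ratio of the two characters has order $>5$.
\end{enumerate}

Let $r_s$ and $t_s$ be the Eisenstein and dihedral depths of $\rho_s(G_\QQ)$, and let $\delta_s$ be the valuation of the different of $E_s/\Qp$.

\begin{theorem}\label{thm:depth}
We have
\[ \sum_p\sum_{s:L\to\Qpb}(r_s+t_s+\delta_s)\log p\ll[L:\QQ]\,k\log(kN). \]
\end{theorem}

The terms $\delta_s$ contribute $\log|\disc L|$. The conjugates of $f$ are linearly independent, and a cusp form of weight $k$ on $\Gamma_1(N)$ is determined by its first $kN^2$ coefficients. So the algebraic integers $a_n$ with $n\le kN^2$ span $L$. Their conjugates have absolute value at most $n^k$, whence $\log|\disc L|\ll[L:\QQ]k\log(kN)$. The rest of this section treats $t_s$ and $r_s$.

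\subsection{Rankin--Selberg sums}

Fix a smooth function $W\ge0$, supported in $[\frac12,1]$, with integral $1$. Let $\Pi,\Pi'$ be everywhere tempered cuspidal automorphic representations of $\GL_m/\QQ$, with $m\in\{2,3\}$. Assume that their central characters have finite order and their analytic conductors are at most $Q$, where $Q\ge2$. For an integer $D$ divisible by all ramified primes, set
\[ S(\Pi,\Pi';D,X)=\sum_{\substack{n\text{ squarefree}\\ (n,D)=1}}\lambda_\Pi(n)\overline{\lambda_{\Pi'}(n)}\,W(n/X). \]
Let $\nu(D)$ be the number of primes dividing $D$.

\begin{lemma}\label{lem:RS}
For all $X>0$,
\[ S(\Pi,\Pi';D,X)=\mathbf 1_{\Pi\cong\Pi'}\,c(\Pi,D)X+O\big(Q^CC^{\nu(D)}X^{3/4}\big). \]
Here $c(\Pi,D)\gg Q^{-C}C^{-\nu(D)}$ depends only on $\Pi$ and the primes dividing $D$, and $c(\Pi,D\ell)=c(\Pi,D)/(1+|\lambda_\Pi(\ell)|^2/\ell)$ for primes $\ell\nmid D$.
\end{lemma}

\begin{proof}
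The corresponding Dirichlet series is
\[ \prod_{\ell\nmid D}\big(1+\lambda_\Pi(\ell)\overline{\lambda_{\Pi'}(\ell)}\ell^{-z}\big)=L(z,\Pi\times\tilde\Pi')Z(z). \]
By temperedness, $Z$ is holomorphic and $O(C^{\nu(D)})$ for $\operatorname{Re}z\ge3/4$, and $Z(1)\gg C^{-\nu(D)}$ if $\Pi\cong\Pi'$. In this region the $L$-function is holomorphic, except for a simple pole at $1$ when $\Pi\cong\Pi'$. Its analytic conductor is $O(Q^C)$ by \cite{BH}, and its residue is $\gg Q^{-C}$ by \cite[Theorem 3]{brumley}. Now apply Mellin inversion, move the contour to $\operatorname{Re}z=3/4$, and use the convexity bound \cite[Chapter 5]{IK}.
\end{proof}

\subsection{Dihedral congruences}

\begin{proposition}
We have $\sum_p\sum_st_s\log p\ll[L:\QQ]\,k\log(kN)$.
\end{proposition}

\begin{proof}
For each $s$ with $t_s>0$, choose a quadratic character $\eta_s$ whose kernel realises $t_s$; the candidates are unramified outside $Np$, hence finite in number. If $p\nmid N$ and $p>5k$, then $\eta_s$ is unramified at $p$. Otherwise a generator of tame inertia would have residual trace zero, contrary to (c). So $\eta_s$ always has conductor at most $5kN$.

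Let $\Pi$ be the unitary automorphic representation attached to $f$. We have $\Pi\otimes\eta_s\not\cong\Pi$, since $f$ is not CM. Choose a squarefree integer $n$ prime to $N$ at random, with probability proportional to $|\lambda_\Pi(n)|^2W(n/X)$. The event that $p\nmid n$ and $\eta_s(n)=-1$ has probability
\[ \frac{S(\Pi,\Pi;Np,X)-S(\Pi,\Pi\otimes\eta_s;Np,X)}{2S(\Pi,\Pi;N,X)}. \]
As $c(\Pi,Np)\ge c(\Pi,N)/3$, Lemma \ref{lem:RS} shows that for a suitable $X=(kN)^C$ this is at least $1/7$, for all $p$ and $s$. When the event occurs, some prime $\ell\mid n$ has $\eta_s(\ell)=-1$, so $v(s(a_n))\ge t_s$. Every $n$ of positive probability has $a_n\ne0$ and $n\le X$, and therefore
\[ \sum_p\sum_sv(s(a_n))\log p=\log|N_{L/\QQ}(a_n)|\le[L:\QQ]\,k\log X. \]
Taking expectations gives the result.
\end{proof}

\subsection{Eisenstein congruences}

At the primes dividing $N$ we need to compare the expansions of a modular form at neighbouring cusps; the case $r=1$ of the next lemma goes back to \cite[VII.3]{DR}. Fix an embedding $\overline\QQ\subset\Qpb$, and write $v(g)$ for the valuation of the expansion of $g$ at $\infty$. On series with bounded denominators this is additive in products, by Gauss's lemma.

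\begin{lemma}\label{lem:cusp}
Let $g\in M_k(\Gamma_0(Mp^r),\varepsilon)$ have algebraic coefficients, where $p\nmid M$ and $r\ge1$. Let $\gamma=\left(\begin{smallmatrix}1&0\\jMp^{r-1}&1\end{smallmatrix}\right)$ with $j\in\ZZ$. Then $v(g|\gamma)\ge v(g)-kp/(p-1)$.
\end{lemma}

\begin{proof}
We may assume that $p\nmid j$ and $v(g)=0$. The form
\[ \Psi(z)=\Delta(p^rz)^p/\Delta(p^{r-1}z) \]
has weight $w=12(p-1)$ on $\Gamma_0(p^r)$, and vanishes only at the cusp $\infty$ of $X_0(p^r)$. The matrix $\gamma$ fixes $\Delta(p^{r-1}z)$, and sends $\Delta(p^rz)$ to $p^{-12}\Delta((p^{r-1}z+b)/p)$ for some $b\in\ZZ$. So $v(\Psi|\gamma)=-12p$.

Let $m$ be the order of $\varepsilon$, and consider the functions $x=\Delta^{p-1}/\Psi$ and $y=(g^w/\Psi^k)^m$ on $X_0(Mp^r)$. The poles of $x$ are exactly the cusps $\beta\infty$ with $\beta\in\Gamma_0(p^r)$, and $y$ is regular elsewhere. So the characteristic polynomial of $y$ over $\overline\QQ(x)$ has coefficients in $\overline\QQ[x]$. It is also the product of the local characteristic polynomials at these cusps.

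For $\beta\in\Gamma_0(p^r)$ we have $v(g|\beta)=v(g)$, by \cite[VII, Corollaire 3.12]{DR}. Thus $y|\beta\in\overline\ZZ_p(\!(q^{1/a})\!)$, where $a$ is the width of the cusp. As $x|\beta=x$ has integral expansion with leading coefficient $1$, this ring is finite free over $\overline\ZZ_p(\!(1/x)\!)$. The local characteristic polynomials therefore have integral coefficients, and so $y$ is integral over $\overline\ZZ_p[x]$. Since $v(x|\gamma)=12p\ge0$, it follows that $v(y|\gamma)\ge0$. This says that $w\,v(g|\gamma)\ge-12pk$.
\end{proof}

For a prime $\ell\equiv1\bmod N$, put $\alpha_\ell=a_\ell-1-\ell^h$. That residual reducibility at a large prime forces $\alpha_\ell\equiv0$ is classical; see \cite{ribet,BD}. We need a version which holds at every prime and modulo prime powers.

\begin{proposition}\label{prop:eis}
Let $\ell\ne p$ be a prime with $\ell\equiv1\bmod N$. Then
\[ r_s\ll v(s(\alpha_\ell))+\begin{cases}0&\text{if }p\nmid N,\ p>5k,\\ k/p+\log k/\log p&\text{if }p\nmid N,\ p\le5k,\\ k+\delta_s+v(\phi(N))&\text{if }p\mid N.\end{cases} \]
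\end{proposition}

\begin{proof}
Suppose $\rho_s$ is upper triangular over $R=\cO_E/p^e$, where $[E:E_s]\le2$, with diagonal characters $\xi_1,\xi_2$. Let $M$ be the prime-to-$p$ part of $N$. At a ramified prime other than $p$, the ramification breaks of $\rho_s$ are smaller than the exponent of its conductor. So by (a), the $\xi_i$ factor through the quotient $\Zp^\times\times(\ZZ/M)^\times$ of $G_\QQ^{\rm ab}$.

By (b), the module $\cO_E^2\otimes_{\Zp}\cO_{\CC_p}$ has an $I_p$-invariant element not divisible by $\varpi$. Its image $y$ in $R^2\otimes\cO_{\CC_p}$ is killed by no element of $\cO_E$ of valuation $<e$.

\emph{Suppose $p\nmid N$.} Lemma \ref{lem:wach} gives $m$ with $|m|\le h$ such that $\xi_2\equiv\chi^m$ and $\xi_1\equiv\chi^{-h-m}$ on $I_p$ modulo $p^{e-\kappa}$. We may assume $e>\kappa$. If $m\in\{0,-h\}$, evaluation at Frobenius gives $v(s(\alpha_\ell))\ge e-\kappa$. If not, then $p\le5k$ by (c). Reducing $y$ modulo $p^{e-\kappa}$, and applying Lemma \ref{lem:tate} first to $\xi_2$ and then to $\xi_1$, we get
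\[ e-\kappa\le8+v(m)+v(m+h)\le8+2\log(2k)/\log p. \]
This proves the first two cases.

\emph{Suppose $p\mid N$.} Let $p^w$ be the number of $p$-power roots of unity in $E$. The different of $\Qp(\mu_{p^w})$ has valuation $\ge w-1$, and that of $E/E_s$ has valuation $\le2$, so $w\le\delta_s+3$. Put
\[ b=w+1+v(\phi(N)),\qquad e_1=e/2-2. \]
We may assume $e_1>2b$.

We first approximate one of the $\xi_i$ by a character of finite order. Two applications of Lemma \ref{lem:tate} to $y$ show that, for some $\xi\in\{\xi_1,\xi_2\}$ and some $j$, a lift $x$ of $\xi(1+2p)$ satisfies $v(\Phi_{p^j}(x))\ge e_1$. At a point where $v(\Phi_{p^i})>i$, the derivative of $\Phi_{p^i}$ has valuation $\le i$, because $\Phi_{p^i}$ divides $X^{p^i}-1$. If $j>w$, Hensel's lemma applied at $x^{p^{j-w-1}}$ would therefore give a root of $\Phi_{p^{w+1}}$ in $E$. So $j\le w$, and by Hensel's lemma $x$ is congruent to a root of unity modulo $p^{e_1-w}$.

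The group $\Zp^\times\times(\ZZ/M)^\times$ is the product of $(1+2p)^{\Zp}$ and finite cyclic groups of orders dividing $\phi(N)$. Applying Hensel's lemma to the values of $\xi$ on generators of these too, we find that $\xi$ is congruent modulo $p^{e_1-b}$ to an $\cO_E^\times$-valued character of finite order. Hence there are primitive Dirichlet characters $\psi$ and $\psi'=\varepsilon\psi^{-1}$, of conductors dividing $Mp^\infty$, such that the series
\[ f_0=\sum_{(n,N)=1}a_nq^n,\qquad G_0=\sum_{(n,N)=1}\ \sum_{m\mid n}\psi(n/m)\psi'(m)m^h\,q^n \]
satisfy $v(f_0-G_0)\ge e_1-b$. Here we have extended $s$ to $\overline\QQ$.

Let $p^a$ be the $p$-part of the conductor of $\psi$. If $a\le v(N)$, the coefficient of $q^\ell$ gives $v(s(\alpha_\ell))\ge e_1-b$, and we are done. Otherwise $p^a$ is also the $p$-part of the conductor of $\psi'$. Then $G_0$ is an Eisenstein series in $M_k(\Gamma_0(M^4p^{2a}),\varepsilon)$, whereas $f_0$ already has level $M^4p^{2a-1}$.

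Let $\operatorname{Tr}$ be the trace from the first of these levels to the second. It is the sum of the operators $|\gamma$ of Lemma \ref{lem:cusp} over $j\bmod p$, and it commutes with the Hecke operators away from $N$. We have $\operatorname{Tr}f_0=pf_0$. On the other hand $\operatorname{Tr}G_0=0$, since the eigenvalues of $G_0$ occur only at levels divisible by the product of the conductors of $\psi$ and $\psi'$ \cite[\S4.7]{miyake}. Lemma \ref{lem:cusp} now gives
\[ 1=v(\operatorname{Tr}(f_0-G_0))\ge e_1-b-2k, \]
which proves the third case.
\end{proof}

By Linnik's theorem \cite[Chapter 18]{IK} there are two primes $\ell\equiv1\bmod N$ below $N^C$, and for each $p$ one of them differs from $p$. Deligne's bound $|a_\ell|\le2\ell^{h/2}$ shows that $\alpha_\ell\ne0$ and that $|N_{L/\QQ}(\alpha_\ell)|\le(4\ell^h)^{[L:\QQ]}$. Moreover
\[ \sum_{p\le5k}\Big(\frac{k\log p}p+\log k\Big)\ll k\log k,\qquad\sum_{p\mid N}\big(k+v(\phi(N))\big)\log p\ll k\log N. \]
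Summing Proposition \ref{prop:eis} over $p$ and $s$ completes the proof of Theorem \ref{thm:depth}.

\section{The joint image}\label{sect:joint}

\subsection{Setup}\label{sect:setup}

Let $\bff=(f_1,\dots,f_n)$ be an independent family, with weights $k_i\le k$, levels $N_i\le N$ and coefficient fields $L_i$. An inner twist of $f_i$ is an automorphism of $L_i$ carrying $f_i$ to its twist by a Dirichlet character. Let $F_i$ be the field fixed by the inner twists. The conductors of the twisting characters divide $4N_i$, and we let $H\subset G_\QQ$ be the common kernel of all of them, for all $i$. Put $L=\prod L_i$, $F=\prod F_i$ and $d=\dim_\QQ F$. The homomorphisms $F\to\CC$ correspond to the twist classes of conjugates of the $f_i$. Counting newforms gives $d\le\dim_\QQ L\ll k^2N^3$.

Let $\rho=(\rho_p)_p:G_\QQ\to\GL_2(L\otimes\hat\QQ)$ be the product of the adelic representations of the $f_i$, where $\hat\QQ$ is the ring of finite adeles. By the work of Momose and Ribet (see \cite[\S2.2]{loeffler}), there is a quaternion algebra $B\subset M_2(L)$ over $F$ such that, after conjugation, $\rho(H)\subset(B\otimes\hat\QQ)^\times$. Choose a maximal order $\fO$ of $B\otimes\hat\QQ$ containing $\rho(H)$, and set
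\[ G(\hat\ZZ)=\{(x,\lambda)\in\fO^\times\times\hat\ZZ^\times:\norm(x_i)=\lambda^{1-k_i}\text{ for all }i\}. \]

\begin{definition}
The \emph{index} of $\bff$ is $\iota(\bff)=[G(\hat\ZZ):(\rho\times\chi)(H)]$.
\end{definition}

This does not depend on $\fO$, since any two choices are conjugate and conjugation preserves Haar measure.

\begin{theorem}\label{thm:upper}
There is an effectively computable absolute constant $C$ such that every independent family with weights $\le k$ and levels $\le N$ satisfies $\iota(\bff)\le(kN)^{Ckd}$.
\end{theorem}

Let $K=\prod_\fp K_\fp$ be the group of elements of norm $1$ in $\fO$, where $\fp$ runs over the primes of $F$, and let $U=\rho(G_{\QQ^{\rm ab}})=\rho(G_\QQ)'$. The norm $\fO^\times\to(\cO_F\otimes\hat\ZZ)^\times$ is surjective, so
\begin{equation}\label{eq:index}
\iota(\bff)=[G_\QQ:H]\cdot[K:U].
\end{equation}
As $[G_\QQ:H]\le(4N)^n\le(4N)^d$, it remains to bound $[K:U]$.

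For each $p$, choose a basis in which $\rho_p$ takes values in $\GL_2(\cO_L\otimes\Zp)$. Each embedding $s:L_i\to\Qpb$ then has invariants $r_s,t_s,\delta_s$ as in \S\ref{sect:setupone}, and we put $h_s=k_i-1$. We write $\sum^*$ for a sum over such embeddings, for all $i$, in which $s$ is given weight $1/[L_i:F_i]$. Theorem \ref{thm:depth}, applied to each $f_i$ with $8N_i$ in place of $N$, gives
\begin{equation}\label{eq:depth}
\sum_p{\sum_s}^*(r_s+t_s+\delta_s)\log p\ll kd\log(kN).
\end{equation}

\subsection{The adjoint trace ring}

Let $T_p$ be the $\Zp$-algebra generated by the elements $u(\rho_p(g))$, for $g\in G_\QQ$. These are integral and fixed by the inner twists, so $T_p\subset\cO_F\otimes\Zp$.

\begin{proposition}\label{prop:disc}
Each $T_p$ is an order in $F\otimes\Qp$, and
\[ \sum_pv(\disc T_p)\log p\ll kd\log(kN). \]
\end{proposition}

\begin{proof}
For $\sigma:F\to\CC$, let $\Pi_\sigma$ be the adjoint lift to $\GL_3$ of a corresponding conjugate of some $f_i$, and put $N_\sigma=N_i$. It is cuspidal \cite{GJ} and tempered, with analytic conductor at most $(kN)^C$. Two newforms with the same adjoint lift are twists of each other \cite{ramakrishnan}, so the $\Pi_\sigma$ are distinct. For squarefree $m$, let $\lambda_\sigma(m)=\lambda_{\Pi_\sigma}(m)$ if $(m,N_\sigma)=1$, and $\lambda_\sigma(m)=0$ otherwise.

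Let $z\ge kN$. We claim that the vectors $(\lambda_\sigma(m))_\sigma$ span $\CC^d$, as $m$ runs over the squarefree integers $\le z^C$ with no prime factor below $z$. To prove this we combine approximate orthogonality, as in \cite{DK}, with a sieve. Take $c_\sigma\in\CC$ with $\sum|c_\sigma|^2=1$. Put
\[ A(m)=\Big|\sum_\sigma c_\sigma\lambda_\sigma(m)\Big|^2W(m/X) \]
for squarefree $m$, and $A(m)=0$ otherwise. For squarefree $a$, Lemma \ref{lem:RS} gives
\begin{align*}
\sum_{a\mid m}A(m)&=\sum_{\sigma,\tau}c_\sigma\overline{c_\tau}\,\lambda_\sigma(a)\overline{\lambda_\tau(a)}\,S(\Pi_\sigma,\Pi_\tau;aN_\sigma N_\tau,X/a)\\
&=X\sum_\sigma|c_\sigma|^2c(\Pi_\sigma,N_\sigma)g_\sigma(a)+O\big((az)^CX^{3/4}\big),
\end{align*}
where $g_\sigma$ is multiplicative with $g_\sigma(\ell)=|\lambda_\sigma(\ell)|^2/(\ell+|\lambda_\sigma(\ell)|^2)\le9/(\ell+9)$.

The fundamental lemma of the sieve \cite[Lemma 6.3]{IK} supplies weights $\beta_a\in[-1,1]$, supported on squarefree $a\le z^C$, with two properties. First, $\sum_{a\mid m}\beta_a$ is bounded above by the indicator function of the integers with no prime factor below $z$. Second,
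\[ \sum_a\beta_ag(a)\ge\tfrac12\prod_{\ell<z}(1-g(\ell)) \]
for every multiplicative $g$ with $0\le g(\ell)\le9/(\ell+9)$. The sum of $A(m)$ over the $m$ with no prime factor below $z$ is therefore at least $z^{-C}X-z^CX^{3/4}$. This is positive when $X$ is a large enough fixed power of $z$, which proves the claim.

For $m$ as in the claim, there is $b_m\in\cO_F$ with $\sigma(b_m)=m^k\lambda_\sigma(m)$ for all $\sigma$. We have $|\sigma(b_m)|\le m^{k+2}$, and
\[ b_m=m^k\prod_{\ell\mid m}\big(u(\rho_p(\mathrm{Frob}_\ell))-1\big)\in T_p\qquad\text{whenever }p\nmid m. \]
Apply the claim first with $z=kN$, and then with a value $z\le(kN)^C$ exceeding all the integers $m$ used the first time. We obtain two lattices of rank $d$ in $\cO_F$, each of discriminant at most $(kN)^{Ckd}$, and every $T_p$ contains one of them.
\end{proof}

Write $T_p=\prod_\fm T_\fm$ as a product of local rings. There are corresponding factors $F_\fm$, $\cO_\fm$, $B_\fm$, $\fO_\fm$ and $K_\fm$ of the $p$-components of $F$, $\cO_F$, $B$, $\fO$ and $K$. We write $s\mid\fm$ if the restriction of $s$ to $F$ factors through $F_\fm$. The rank of $T_\fm$ is then $d_\fm=\sum^*_{s\mid\fm}1$.

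\subsection{Good components}

We call $\fm$ \emph{good} if the following hold, and \emph{bad} otherwise:
\begin{itemize}
\item $T_\fm$ is \'etale over $\Zp$, so that it is the completion of some $\cO_{F_i}$ at an unramified prime $\fp$;
\item $p>5k$ and $p\nmid N_i$;
\item $r_s=t_s=0$ for some $s\mid\fm$.
\end{itemize}

\begin{lemma}\label{lem:bad}
We have $\sum_p\sum_{\fm\ \mathrm{bad}}d_\fm\log p\ll kd\log(kN)$.
\end{lemma}

\begin{proof}
If the first condition fails, the radical of $T_\fm/p$ has dimension at least $d_\fm/2$. It lies in the kernel of the trace form, so $d_\fm\le2v(\disc T_\fm)$, and Proposition \ref{prop:disc} applies. Failures of the second condition contribute $O(d(k+\log N))$. If only the third fails, then $r_s+t_s+\delta_s\ge\frac12$ for every $s\mid\fm$: we have $\delta_s\ge\frac12$ if $E_s$ is ramified, and otherwise a positive depth is at least $\frac12$. Now use \eqref{eq:depth}.
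\end{proof}

The next argument follows those of Serre and Ribet; compare \cite[\S\S1.2, 3.2]{loeffler}.

\begin{proposition}\label{prop:good}
If $\fm$ is good, then $U$ contains the subgroup $K_\fm=K_\fp$ of $K$.
\end{proposition}

\begin{proof}
Take $s\mid\fm$ with $r_s=t_s=0$. The projective residual image of $\rho_s$ is absolutely irreducible and not dihedral, and by (c) it has an element of order $>5$. By Dickson's classification it is conjugate to $\PSL_2(\FF)$ or $\PGL_2(\FF)$, for a finite field $\FF$ of characteristic $p$. This field is generated by the residual values of $u$, so it is the residue field of $T_\fm$. We obtain a surjection of $U$ onto the simple group $S=\PSL_2(\FF)$.

We claim that the normal subgroup $U\cap K_\fp$ still surjects onto $S$. If not, it maps trivially. It is the intersection of the kernels of the projections $U\to K_\fq$ for $\fq\ne\fp$, so by compactness some finite intersection of these kernels maps trivially. Then one of the kernels does, since otherwise their iterated commutator would surject onto $S$. Thus $U\to S$ factors through the projective residual representation of some embedding $s'$ above a prime $\fq\ne\fp$.

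By Dickson's classification again, the image of $U$ under this second representation is $A_5$ or a simple group $\PSL_2(\FF')$. It is therefore isomorphic to $S$, and as $p\ge11$ we have $\fq\mid p$ and $\FF'\cong\FF$. The isomorphism is the composite of a field automorphism and a conjugation in $\PGL_2(\FF)$, and it is compatible with conjugation by $G_\QQ$. Since $\PGL_2(\FF)$ acts faithfully on $S$, it identifies the two projective representations of $G_\QQ$. So the homomorphisms $T_p\to\overline\FF_p$ given by $s$ and $s'$ have the same kernel. This is impossible, as $\fp$ is the only prime above $\fm$.

This proves the claim. In particular $K_\fp$ is not prosolvable, so $B$ is split at $\fp$ and $K_\fp\cong\SL_2(T_\fm)$. The kernel of its reduction to $\PSL_2(\FF)$ is prosolvable, so $U\cap K_\fp$ surjects onto this quotient. For an unramified ring with $p\ge5$, no proper closed subgroup does so \cite[Lemma 1.1.1]{loeffler}.
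\end{proof}

\subsection{Arbitrary components}

Put $m_p=1$ for odd $p$, and $m_2=\log(kN)$.

\begin{proposition}\label{prop:any}
For each $p$ there are open subgroups $D_\fm\subset K_\fm$ with
\[ \log_p[K_\fm:D_\fm]\ll v(\disc T_\fm)+{\sum_{s\mid\fm}}^*\big(m_p+v(h_s)+r_s+t_s\big). \]
They may be chosen so that $\prod_\fm D_\fm$ lies in $U$ if $p$ is odd, and in the projection of $U$ to $\prod_{\fp\mid2}K_\fp$ if $p=2$.
\end{proposition}

\begin{proof}
Let $A=\cO_L\otimes\Zp$, with radical $J$. Let $P_0$ be the subgroup of $\rho_p(G_\QQ)$ of elements trivial modulo $J$ if $p$ is odd, and modulo $16$ if $p=2$. Then $P=\{g/\sqrt{\det g}:g\in P_0\}$ is a group as in \S\ref{sect:pink}. It is normalised by $\rho_p(G_\QQ)$, and $P'=P_0'$ lies in the projection of $U$.

For odd $p$ we even have $P'\subset U$. Indeed, let $\Sigma$ be a Sylow pro-$p$ subgroup of $\rho(G_\QQ)$; its projection at $p$ contains $P_0$. At a prime of $L$ not above $p$, its projection is a finite $p$-group with a faithful two-dimensional representation in characteristic zero, and so is abelian. Thus $\Sigma'\subset U$ is supported at $p$ and contains $P'$.

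Let $\Lambda$ be the span of $\theta(P)$. Put $M=[\Lambda,\Lambda]$ if $p$ is odd, and $M=4^b[\Lambda,\Lambda]$ if $p=2$, with $b\ll\log(kN)$ as in Proposition \ref{prop:pink}. By that proposition, $\theta^{-1}(M)$ is a subgroup of $P'$. In particular $M$ consists of trace zero elements of $B\otimes\Qp$. By Lemma \ref{lem:module} it is a $T_p$-module. Hence $M=\bigoplus M_\fm$, and $\theta^{-1}(M)$ is the product of the groups $D_\fm=\theta^{-1}(M_\fm)$.

We next bound $M$ from below at each embedding $s$. Let $I=I_p\cap\rho_p^{-1}(P_0)$. The Sylow $p$-subgroup of $I_p/I$ has a subnormal series of length $O(m_p)$ with elementary abelian quotients. For odd $p$ it is itself elementary abelian. For $p=2$ one uses the congruence subgroups modulo the $J^{2^j}$, noting that ramification indices in $L$ are at most $(kN)^C$. If all of $s(\Lambda)$ is divisible by $p^a$, then $s(P)$ is trivial modulo $p^a$, so $I$ acts trivially on $\fsl_2(\cO_{E_s})/p^a$. The adjoint representation has the Hodge--Tate weight $h_s$. So by Lemma \ref{lem:nontrivial}, $s(\Lambda)$ has an element of valuation $O(m_p+v(h_s))$. By Lemma \ref{lem:stable}, the $\cO_{E_s}$-span of $s(M)$ now contains $p^{b_s}\fsl_2(\cO_{E_s})$, where
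\[ b_s\ll m_p+v(h_s)+r_s+t_s. \]
Since $T_p$ is an order, $M_\fm$ is therefore a lattice in the trace zero subspace $B^0_\fm$ of $B_\fm$.

Normalise Haar measure on $B_\fm^0$ so that $\fO^0_\fm=\fO_\fm\cap B_\fm^0$ has volume $1$, and give the norm one group the corresponding Haar measure. The Jacobians of $X\mapsto\sqrt{1-\det X}+X$ and of $\exp$ are $(1-\det X)^{-1/2}$ and $(\sinh\mu/\mu)^2$, where $\mu^2=-\det X$. These are units on the sets we use, so $D_\fm$ and $M_\fm$ have the same volume. The subgroup $\exp(p^2\fO_\fm^0)$ of $K_\fm$ has volume at most $1$ and index at most $p^{8d_\fm}$. Interpreting indices of lattices as ratios of volumes, we get
\[ [K_\fm:D_\fm]\le p^{8d_\fm}\,[\fO_\fm^0:\cO_\fm M_\fm]\,[\cO_\fm M_\fm:M_\fm]. \]

By Lemma \ref{lem:basis}, the last factor is at most $[\cO_\fm:T_\fm]^3\le p^{3v(\disc T_\fm)/2}$. For the middle one, let $x\in F_\fm$ be the determinant of an $\cO_\fm$-basis of $\cO_\fm M_\fm$ relative to one of $\fO_\fm^0$. The ring $s(\fO_\fm)$ can be conjugated into $M_2(\cO_{E_s})$, and conjugation has determinant $1$ on $\fsl_2$. Hence $v(s(x))\le3b_s$, and
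\[ \log_p[\fO_\fm^0:\cO_\fm M_\fm]={\sum_{s\mid\fm}}^*v(s(x))\le3{\sum_{s\mid\fm}}^*b_s.\qedhere \]
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:upper}]
By Propositions \ref{prop:good} and \ref{prop:any}, the closed group $U$ contains the product of the $K_\fm$ for good $\fm$ and the $D_\fm$ for bad $\fm$ of odd residue characteristic. Its projection at $2$ contains the product of the remaining $D_\fm$. Hence
\[ \log[K:U]\le\sum_{\fm\ \mathrm{bad}}\log[K_\fm:D_\fm]. \]
Insert the estimate of Proposition \ref{prop:any}. The discriminants contribute $O(kd\log(kN))$ by Proposition \ref{prop:disc}. So do the depths, by \eqref{eq:depth}, and the terms $m_p$ for odd $p$, by Lemma \ref{lem:bad}. The terms $m_2$ and $v(h_s)$ contribute $O(d\log(kN))$. We conclude by \eqref{eq:index}.
\end{proof}

\section{Optimality}\label{sect:lower}

\subsection{Congruences force a large index}

\begin{theorem}\label{thm:lower}
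There is an absolute constant $c>0$ such that, for all $k\ge2$ and $N\ge1$ with $kN$ sufficiently large, some independent family with weights $\le k$ and levels $\le N$ satisfies $\iota(\bff)\ge(kN)^{ckd}$.
\end{theorem}

We use families whose Hecke eigenvalues span a lattice of large index. For the growth of such indices at a fixed prime in a single weight, compare \cite{CE}.

Let $\cS$ be a finite $\Gal(\Qpb/\Qp)$-stable set of newforms of weight $\ge2$ with coefficients in $\Qpb$. Call $\cS$ \emph{twist-free} if no twist of a member by a non-trivial character is again a member. Let $E_\cS$ be the \'etale $\Qp$-algebra of Galois-equivariant functions $\cS\to\Qpb$, and $\cO_\cS$ its maximal order. The $n$-th Fourier coefficient defines an element $a_n\in\cO_\cS$. Write $K_p$ and $U_p$ for the projections of $K$ and $U$ at $p$, so that $\iota(\bff)\ge\prod_p[K_p:U_p]$.

\begin{lemma}\label{lem:trace}
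Let $\cS$ be twist-free, and let $\cT\subset\cO_\cS$ be a lattice containing $a_\ell$ for almost all primes $\ell$. Let $\bff$ be an independent family such that each member of $\cS$ is a twist of a conjugate of some $f_i$. Then $[K_p:U_p]\ge10^{-d}\,[\cO_\cS:\cT]$.
\end{lemma}

\begin{proof}
Passing to twist classes embeds $\cS$ equivariantly in $\operatorname{Hom}(F,\Qpb)$, so $E_\cS$ is a direct factor of $F\otimes\Qp$. The Galois representation attached to $\cS$ is defined over $E_\cS$. On $G_{\QQ^{\rm ab}}$ it has the same traces as the corresponding factor of $\rho_p$, which has open image. So $B$ is split at these primes, and the corresponding factor of $K_p$ is $\SL_2(\cO_\cS)$. By Chebotarev's theorem, the image of $U_p$ in this factor has all its traces in $\cT$.

It now suffices to show that, for each $p$-adic field $E$, the trace of a random element of $\SL_2(\cO_E)$ has density at most $10$ on $\cO_E$. Let $Q$ be the order of the residue field. We fix $t$ and count the solutions $(a,b,c)$ of $bc=a(t-a)-1$ modulo $\varpi^n$. For $0\le i\le n$, at most $Q^{n-i}$ values of $b$ generate the ideal $(\varpi^i)$. For each of them there are at most $2Q^{n-i/2}$ values of $a$ with $\varpi^i\mid a(t-a)-1$, and then $Q^i$ values of $c$. The total is less than $7Q^{2n}$, while $\#\SL_2(\cO_E/\varpi^n)\ge\frac34Q^{3n}$.
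\end{proof}

The next lemma counts divided congruences in the sense of Katz \cite{katz}.

\begin{lemma}\label{lem:katz}
Let $W_0,\dots,W_m\subset\Qp[\![q]\!]$ be spaces of cusp forms of distinct weights, each spanned over $\Qpb$ by newforms. Let $\cS$ be the set of these newforms, and $\cT\subset\cO_\cS$ the span of the $a_n$. Suppose some $A\in1+p\Zp[\![q]\!]$ satisfies $AW_i\subset W_{i+1}$ for all $i<m$. Then
\[ \log_p[\cO_\cS:\cT]\ge\sum_i(m-i)\dim W_i. \]
\end{lemma}

\begin{proof}
The space $\bigoplus W_i$ embeds in $\Qp[\![q]\!]$ and is dual to $E_\cS$. The lattice dual to $\cT$ is $D=(\bigoplus W_i)\cap\Zp[\![q]\!]$. The lattice dual to $\cO_\cS$ lies in $\bigoplus D_i$, where $D_i=W_i\cap\Zp[\![q]\!]$. So it is enough to bound $[D:\bigoplus D_i]$ from below.

For $i\le j$ and $g\in D_i$, the series $((A-1)/p)^{j-i}g$ lies in $D\cap(W_0\oplus\dots\oplus W_j)$, and its component in $W_j$ is $p^{i-j}A^{j-i}g$. The lattices $A^{j-i}D_i$ form a flag of saturated sublattices of $D_j$. These components therefore span a lattice containing $D_j$ with index $\prod_{i<j}p^{\dim W_i}$. Multiply over $j$.
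\end{proof}

\subsection{The level one case}\label{sect:levelone}

Let $k$ be large, and let $\bff$ contain one form from each Galois orbit of level one cuspidal eigenforms of weight $\le k$. Then $d\asymp k^2$, and for every $p$ the set $\cS$ of all these eigenforms is twist-free. For $5\le p\le k/4$, apply Lemma \ref{lem:katz} to each class of weights modulo $p-1$, taking for $A$ the Eisenstein series $E_{p-1}$. The direct sum $\cT$ of the resulting lattices has
\[ \log_p[\cO_\cS:\cT]\ge\sum_{j\le k}\Big\lfloor\frac{k-j}{p-1}\Big\rfloor\dim S_j(\SL_2(\ZZ))\gg\frac{kd}p. \]
Summing Lemma \ref{lem:trace} over these primes gives $\log\iota(\bff)\gg kd\log k$, since the factors $10^{-d}$ contribute only $O(kd)$. Together with Theorem \ref{thm:upper}, this shows that $\log\iota(\bff)\asymp k^3\log k$.

\subsection{The prime level case}\label{sect:prime}

Let $k\ge3$, let $p>8k$ be a large prime, and let $\omega$ be the Teichm\"uller character. Let $A$ be the Eisenstein series of weight $1$, level $p$ and character $\omega^{-1}$ with constant term $1$. Since $v(B_{1,\omega^{-1}})=-1$, we have $A\equiv1\bmod p$. For each even $a$ with $k<a<(p-1)/2$, apply Lemma \ref{lem:katz} to the spaces
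\[ S_j(\Gamma_0(p),\omega^{a-j}),\qquad2\le j\le k. \]
These are spanned by newforms, and have dimension $(j-1)(p+1)/12+O(1)$.

Let $\cS$ be the set of all the newforms which occur. A newform of level $p$ and character $\varepsilon\ne1$ has just one non-trivial twist of level $p$, and that twist has character $\varepsilon^{-1}$. Our exponents $a-j$ lie strictly between $0$ and $(p-1)/2$, so $\cS$ is twist-free. Summing over $a$, we obtain a lattice with $\log_p[\cO_\cS:\cT]\gg k^3p^2$. Let $\bff$ be a set of representatives of $\cS$ up to conjugation and twist. Then
\[ d\le\sum_{j=2}^k\dim S_j(\Gamma_1(p))\ll k^2p^2, \]
and Lemma \ref{lem:trace} gives $\log\iota(\bff)\gg kd\log p$.

\subsection{The weight two case}\label{sect:two}

Here we use congruences between forms of different local types, as in \cite{CDT}. Let $p$ be large, let $r$ be even with $2\le r<(p-3)/2$, and put $\sigma_r=\operatorname{Sym}^r\FF_p^2$. The group $\GL_2(\FF_p)$ has an irreducible principal series representation and a cuspidal representation whose reductions each consist of $\sigma_r$ and one other constituent, of dimension $p-r$ and $p-2-r$ respectively \cite[\S3.1]{CDT}.

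Both are defined over $\Qp$, since their characters are, and each contains some character of $\left(\begin{smallmatrix}*&0\\0&1\end{smallmatrix}\right)$ exactly once. Choose lattices $V_r,V_r'$ in them having $\sigma_r$ as a quotient. In each case $\sigma_r$ is the smaller constituent. So, as $r$ varies, none of these representations is a twist of another, or a non-trivial twist of itself.

Write $H^i(-)$ for the cohomology of $\SL_2(\ZZ)$, with its Hecke operators at the primes $\ell\ne p$. The groups $H^1(V_r)$ and $H^1(V_r')$ are torsion-free, since the reductions of $V_r$ and $V_r'$ have no invariants. Both surject onto $H^1(\sigma_r)$, since $H^2$ vanishes on $\Zp$-modules. By the Eichler--Shimura isomorphism, $H^1(V_r')$ is entirely cuspidal, and the cuspidal part $M$ of $H^1(V_r)$ is saturated of corank at most $2$. The eigensystems in $M$ and $H^1(V_r')$ are those of two sets $\cS_r,\cS_r'$ of weight two newforms of level dividing $p^2$, having the corresponding types at $p$, and each occurs twice. Comparison of types shows that the union $\cS$ of all these sets is disjoint and twist-free.

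Let $Y$ be the image of $M$ in $H^1(\sigma_r)$, so that $\dim Y\ge2\dim S_{r+2}(\SL_2(\ZZ))-2$. Let $T\subset\cO_{\cS_r}$, $T'\subset\cO_{\cS_r'}$ and $\cT_r\subset T\times T'$ be the orders generated by the $a_\ell$ for $\ell\ne p$. The Hecke algebra $\overline T$ of $Y$ is a common quotient of $T$ and $T'$, and $\cT_r$ lies in their fibre product over $\overline T$. By Lemma \ref{lem:basis} with $m=2$,
\[ [\cO_{\cS_r}\times\cO_{\cS_r'}:\cT_r]\ge[\cO_{\cS_r}:T]\cdot\#\overline T\ge(\#Y)^{1/2}. \]
Hence $\cT=\bigoplus_r\cT_r$ has $\log_p[\cO_\cS:\cT]\gg p^2$.

Let $\bff$ be a set of representatives of $\cS$ up to conjugation and twist. The character of any conjugate of a member of $\cS$ is an even character modulo $p$, hence a square. So each such conjugate has a twist in $S_2(\Gamma_0(p^2))$, and $d\ll p^2$. Lemma \ref{lem:trace} gives $\log\iota(\bff)\gg d\log p$.

\begin{proof}[Proof of Theorem \ref{thm:lower}]
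If $k=2$, use \S\ref{sect:two} with a prime $p$ between $\sqrt N/2$ and $\sqrt N$. If $k\ge3$ and $N>16k$, use \S\ref{sect:prime} with a prime $p$ between $N/2$ and $N$. In both cases $p$ is large and $\log p\gg\log(kN)$. In the remaining case $k$ is large and $\log k\gg\log(kN)$, and we use \S\ref{sect:levelone}.
\end{proof}

\begin{thebibliography}{99}

\bibitem{ax} J.~Ax, \emph{Zeros of polynomials over local fields---the Galois action}, J. Algebra \textbf{15} (1970), 417--428.

\bibitem{bellaiche} J.~Bella\"iche, \emph{Image of pseudo-representations and coefficients of modular forms modulo $p$}, Adv. Math. \textbf{353} (2019), 647--721.

\bibitem{berger} L.~Berger, \emph{Limites de repr\'esentations cristallines}, Compos. Math. \textbf{140} (2004), 1473--1498.

\bibitem{BD} N.~Billerey and L.~Dieulefait, \emph{Explicit large image theorems for modular forms}, J. Lond. Math. Soc. \textbf{89} (2014), 499--523.

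\bibitem{brumley} F.~Brumley, \emph{Effective multiplicity one on $\GL_N$ and narrow zero-free regions for Rankin--Selberg $L$-functions}, Amer. J. Math. \textbf{128} (2006), 1455--1474.

\bibitem{BH} C.~Bushnell and G.~Henniart, \emph{An upper bound on conductors for pairs}, J. Number Theory \textbf{65} (1997), 183--196.

\bibitem{CE} F.~Calegari and M.~Emerton, \emph{The Hecke algebra $T_k$ has large index}, Math. Res. Lett. \textbf{11} (2004), 125--137.

\bibitem{carayol} H.~Carayol, \emph{Sur les repr\'esentations $\ell$-adiques associ\'ees aux formes modulaires de Hilbert}, Ann. Sci. \'Ecole Norm. Sup. \textbf{19} (1986), 409--468.

\bibitem{chen1} J.~Chen, \emph{Explicit adelic index and local congruence bounds for abelian varieties of $\GL_2$-type}, arXiv:2612.49784.

\bibitem{chen2} J.~Chen, \emph{An explicit open image theorem for products of abelian varieties of $\GL_2$-type}, arXiv:2612.49910.

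\bibitem{CDT} B.~Conrad, F.~Diamond and R.~Taylor, \emph{Modularity of certain potentially Barsotti--Tate Galois representations}, J. Amer. Math. Soc. \textbf{12} (1999), 521--567.

\bibitem{CLM} A.~Conti, J.~Lang and A.~Medvedovsky, \emph{Big images of two-dimensional pseudorepresentations}, arXiv:1904.10519.

\bibitem{DR} P.~Deligne and M.~Rapoport, \emph{Les sch\'emas de modules de courbes elliptiques}, Lecture Notes in Math. \textbf{349}, Springer, 1973, 143--316.

\bibitem{DDMS} J.~Dixon, M.~du Sautoy, A.~Mann and D.~Segal, \emph{Analytic pro-$p$ groups}, 2nd ed., Cambridge Univ. Press, 1999.

\bibitem{DK} W.~Duke and E.~Kowalski, \emph{A problem of Linnik for elliptic curves and mean-value estimates for automorphic representations}, Invent. Math. \textbf{139} (2000), 1--39.

\bibitem{edixhoven} B.~Edixhoven, \emph{The weight in Serre's conjectures on modular forms}, Invent. Math. \textbf{109} (1992), 563--594.

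\bibitem{faltings} G.~Faltings, \emph{Hodge--Tate structures and modular forms}, Math. Ann. \textbf{278} (1987), 133--149.

\bibitem{furio} L.~Furio, \emph{Effective bounds for adelic Galois representations attached to elliptic curves over the rationals}, arXiv:2412.10340.

\bibitem{GJ} S.~Gelbart and H.~Jacquet, \emph{A relation between automorphic representations of $\GL(2)$ and $\GL(3)$}, Ann. Sci. \'Ecole Norm. Sup. \textbf{11} (1978), 471--542.

\bibitem{GR} J.~Goldman and G.-C.~Rota, \emph{On the foundations of combinatorial theory IV}, Stud. Appl. Math. \textbf{49} (1970), 239--258.

\bibitem{IK} H.~Iwaniec and E.~Kowalski, \emph{Analytic number theory}, Amer. Math. Soc., 2004.

\bibitem{katz} N.~Katz, \emph{Higher congruences between modular forms}, Ann. of Math. \textbf{101} (1975), 332--367.

\bibitem{loeffler} D.~Loeffler, \emph{Images of adelic Galois representations for modular forms}, Glasg. Math. J. \textbf{59} (2017), 11--25; arXiv:1411.1789.

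\bibitem{lombardo1} D.~Lombardo, \emph{Bounds for Serre's open image theorem for elliptic curves over number fields}, Algebra Number Theory \textbf{9} (2015), 2347--2395.

\bibitem{lombardo2} D.~Lombardo, \emph{An explicit open image theorem for products of elliptic curves}, J. Number Theory \textbf{168} (2016), 386--412.

\bibitem{miyake} T.~Miyake, \emph{Modular forms}, Springer, 1989.

\bibitem{momose} F.~Momose, \emph{On the $l$-adic representations attached to modular forms}, J. Fac. Sci. Univ. Tokyo Sect. IA Math. \textbf{28} (1981), 89--109.

\bibitem{peaucelle} B.~Peaucelle, \emph{Explicit small image theorems for residual modular representations}, arXiv:2010.13426.

\bibitem{pink} R.~Pink, \emph{Classification of pro-$p$ subgroups of $\SL_2$ over a $p$-adic ring, where $p$ is an odd prime}, Compos. Math. \textbf{88} (1993), 251--264.

\bibitem{ramakrishnan} D.~Ramakrishnan, \emph{Recovering modular forms from squares}, appendix to \cite{DK}.

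\bibitem{ribet} K.~Ribet, \emph{On $l$-adic representations attached to modular forms II}, Glasgow Math. J. \textbf{27} (1985), 185--194.

\bibitem{scholl} A.~Scholl, \emph{Motives for modular forms}, Invent. Math. \textbf{100} (1990), 419--430.

\bibitem{serre72} J.-P.~Serre, \emph{Propri\'et\'es galoisiennes des points d'ordre fini des courbes elliptiques}, Invent. Math. \textbf{15} (1972), 259--331.

\bibitem{serreLF} J.-P.~Serre, \emph{Local fields}, Springer, 1979.

\bibitem{tate} J.~Tate, \emph{$p$-divisible groups}, Proc. Conf. Local Fields (Driebergen, 1966), Springer, 1967, 158--183.

\end{thebibliography}

\end{document}
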